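\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The glassy phase of sparse non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the edge of the spectrum of a directed Erd\H{o}s--R\'enyi graph with constant mean degree $d>1$, independent complex weights $\xi$ and a bounded random diagonal $D$. The cavity method predicts the curve $d\,\E|\xi|^2\,\E|z-D|^{-2}=1$. We prove that the edge is the boundary of the region where $d\,\E|\xi|^q\,\E|z-D|^{-q}<1$ for some $q\in(0,2]$. The prediction fails when the best exponent is smaller than $2$, which is the glassy phase of complex branching random walks. We also find the limit laws of the outliers, of the spectral radius and of the largest real part of an eigenvalue. The weights may be discrete and need only a moment of some positive order. The proof combines glassy phase estimates with Montel's theorem, and uses no bound on small singular values.
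\end{abstract}

\noindent{\bf Key words:} sparse random matrices, spectral edge, Alon--Boppana bound, freezing, glassy phase.

\tableofcontents

\section{Introduction}

In \cite{NM16,NM20}, Neri and Metz used the cavity method to study the linear stability of large systems interacting through a sparse directed network. The basic example is the $n\times n$ matrix
\begin{equation}\label{model}
M_n=\mathrm{diag}(D_1,\dots,D_n)+A,\qquad A_{ij}=b_{ij}\,\xi_{ij},
\end{equation}
where the $b_{ij}$ are Bernoulli variables of mean about $d/n$, the $\xi_{ij}$ are copies of a weight $\xi$, the $D_i$ are copies of a variable $D$, and all are independent. Stability is decided by the outermost eigenvalues, so one needs to know where the spectrum ends. A second moment computation on a tree leads to the following prediction (see also \cite{MN,TNV}).

\begin{conjecture}\label{conj}
For $d>1$, the bulk of the spectrum of $M_n$ is bounded, as $n\to\infty$, by the curve
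\begin{equation}\label{cavity}
d\,\E|\xi|^2\;\E|z-D|^{-2}=1 .
\end{equation}
In particular, its radius is $(d\,\E|\xi|^2)^{1/2}$ when $D=0$.
\end{conjecture}

The same works predict outliers produced by the mean of the weights and by short cycles.

Rigorous results have mostly concerned $D=0$. Upper bounds based on second moments are proved for bounded weights in \cite{BCN,CS}. For $\xi=1$, Coste \cite{Coste} gave a short proof that the second eigenvalue has modulus at most $\sqrt d+o(1)$. He recorded the matching lower bounds, for this model and for those of \cite{CS}, as open problems of Alon--Boppana type. Sah, Sahasrabudhe and Sawhney \cite{SSS} then proved that the empirical spectral measure converges for $\xi=1$, and noted that their proof adapts to weights with enough moments. Recently, Coste and Zhu \cite{CZ} established the lower bound $\sqrt d$ for $\xi=1$. Related lower bounds are due to McKenzie \cite{McK} for the non-backtracking operator and to Bordenave and Zhu \cite{BZ} for the directed configuration model. Heiny and Louvaris \cite{HL} give a general criterion for the outer radius of a measure that satisfies a cavity recursion, and apply it to self-normalized heavy-tailed matrices under a bounded density assumption. We do not exclude that their criterion covers the candidate limiting measure of \eqref{model} when $D=0$. Passing from such a measure to the eigenvalues normally requires control of small singular values.

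We determine the edge of \eqref{model} for every weight with a moment of positive order and every bounded $D$. Conjecture \ref{conj} turns out to hold in one phase and to fail in another. It fails, for instance, for Gaussian weights with $d=2$, and for some unweighted graphs with a two-valued diagonal. The cause is the glassy phase of complex polymers on trees. This phase goes back to Cook and Derrida \cite{CD}, who related it to Lyapunov exponents of products of sparse matrices, and to Derrida, Evans and Speer \cite{DES}. Our starting point is its analysis for branching Brownian motion by Madaule, Rhodes and Vargas \cite{MRV}: average a square over the phases with the moduli fixed, and take only a fractional moment over the moduli.

Section 2 contains the result, some examples and an outline of the argument. Section 3 contains the proof, followed by the lemmas on which it rests.

\section{Setup and main result}

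\subsection{Setup and main result}

Let $M_n$ be as in \eqref{model}, with $\P(b_{ij}=1)=p=p_n$ for all $1\le i,j\le n$. We say that there is an edge $i\to j$ when $b_{ij}=1$. Throughout, we assume that
\begin{itemize}
\item $np_n\to d\in(1,\infty)$;
\item $\xi$ is complex, $\xi\ne0$ almost surely, and $\E|\xi|^{q}<\infty$ for some $q>0$;
\item $D$ is complex and bounded.
\end{itemize}
Let $N_n(U)$ be the number of eigenvalues of $M_n$ in $U$, with algebraic multiplicity. Let $\Omega$ be the unbounded connected component of the complement of the support of $D$. For $z\in\Omega$, set
\begin{equation}\label{defR}
m(q,z)=d\,\E|\xi|^q\;\E|z-D|^{-q},\qquad R(z)=\inf_{0<q\le2}m(q,z)^{1/q},
\end{equation}
and
\[
O=\{z\in\Omega:\ R(z)<1\},\qquad \Sigma=\C\setminus O .
\]
The set $O$ is open and contains all large $z$. Thus $\Sigma$ is compact and $\widehat O=O\cup\{\infty\}$ is open in the Riemann sphere.

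We now describe the outliers. Independently for each $\ell\ge1$, take a Poisson number, with mean $d^\ell/\ell$, of \emph{cycles} $c$ of length $|c|=\ell$. Each cycle carries its own independent copies $(\xi_i,D_i)_{i\le\ell}$, and we put
\[
\pi_c(z)=\prod_{i=1}^{\ell}\frac{\xi_i}{z-D_i}.
\]
Let $O'\subset O$ be the set of $z$ such that $m(q,z)<1$ for some $q\in(1,2]$. If $O'$ is not empty, then $\xi$ is integrable, and we put
\[
\mu(z)=d\,\E\xi\;\E(z-D)^{-1}.
\]
Let $\mathcal Z$ be the point process formed by the roots in $O$ of all the equations $\pi_c(z)=1$ and the roots in $O'$ of $\mu(z)=1$, with multiplicities.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] The process $\mathcal Z$ is locally finite on $\widehat O$. The point process of the eigenvalues of $M_n$ in $O$ converges in law to $\mathcal Z$, for the vague topology on $\widehat O$.
\item[(ii)] For every open set $U$ that meets $\partial\Sigma$, we have $N_n(U)\to\infty$ in probability.
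\item[(iii)] If moreover the law of $\xi$ is rotation invariant, then $\liminf_n \E N_n(U)/n>0$ for every such $U$.
\end{enumerate}
\end{theorem}

So a tight number of eigenvalues lie outside any neighbourhood of $\Sigma$, and eigenvalues accumulate at every point of its boundary.

\begin{corollary}\label{cor}
The spectral radius $\rho_n$ of $M_n$ converges in law to $\max\{|z|:z\in\Sigma\cup\mathcal Z\}$. The largest real part of an eigenvalue converges in law to $\max\{\mathrm{Re}\,z:z\in\Sigma\cup\mathcal Z\}$.

When $D=0$, the set $\Sigma$ is the closed disc centred at $0$ with radius
\begin{equation}\label{R0}
R_0=\inf_{0<q\le2}\big(d\,\E|\xi|^q\big)^{1/q}.
\end{equation}
In that case, put $\rho_0=|d\,\E\xi|$ if $d\,\E|\xi|^q<|d\,\E\xi|^q$ for some $q\in(1,2]$, and $\rho_0=R_0$ otherwise. The limit $\rho$ of $\rho_n$ satisfies $\rho\ge\rho_0$ and
\[
\P(\rho\le x)=\exp\Big(-\sum_{\ell\ge1}\frac{d^\ell}{\ell}\,\P\big(|\xi_1\cdots\xi_\ell|>x^\ell\big)\Big),\qquad x>\rho_0 .
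\]
\end{corollary}

\begin{rem}
Let $D=0$ and $\E|\xi|^2=1$, and write $\phi(q)=\ln(d\,\E|\xi|^q)$. The derivative of $\phi(q)/q$ has the sign of $q\phi'(q)-\phi(q)$, which is nondecreasing. Hence the conjectured radius $\sqrt d$ is correct if and only if
\[
\E\big[|\xi|^2\ln|\xi|^2\big]\le\ln d .
\]
Unless $|\xi|$ is constant, this fails for $d$ close to $1$. For real Gaussian weights it fails exactly when $d<\frac12e^{2-\gamma_E}\approx2.07$, where $\gamma_E$ is Euler's constant. Note also that \eqref{R0} is finite for weights of infinite variance. For $\xi=1$ we recover the convergence of the second largest modulus to $\sqrt d$, which is due to \cite{CZ}.
\end{rem}

\begin{rem}
Freezing also occurs without weights. Take $\xi=1$, $1<d<2$ and $D$ uniform on $\{-b,b\}$. For large $b$, the curve \eqref{cavity} is close to two circles of radius $\sqrt{d/2}$ around $\pm b$. But if $z$ is at distance at least $r$ from both points, then $m(q,z)\le\frac d2(r^{-q}+b^{-q})$. This is less than $1$ if we take $q$ small and then $b$ large. So $\Sigma$ lies within distance $o(1)$ of $\{-b,b\}$ as $b\to\infty$.
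\end{rem}

\begin{rem}
Take $D=0$ and $\xi=e^{\gamma X+i\beta Y}$, with $X,Y$ independent standard Gaussians and $\gamma,\beta\ge0$. Put $a=\ln d$. Then
\[
\ln\rho_0=\begin{cases}
\gamma\sqrt{2a}&\text{if }\gamma^2\ge a/2\text{ and }\gamma+\beta\ge\sqrt{2a},\\
a/2+\gamma^2&\text{if }\gamma^2\le a/2\text{ and }\gamma^2+\beta^2\ge a,\\
a+(\gamma^2-\beta^2)/2&\text{otherwise.}
\end{cases}
\]
These are the phases II, III and I of the diagram in \cite{MRV}, with $\ln d$ in place of the dimension. The mean produces an outlier exactly in phase I.
\end{rem}

\subsection{Heuristic of the proof}

Put $W_{ij}(z)=A_{ij}/(z-D_i)$. The eigenvalues in $\Omega$ are the zeros of $\det(I-W(z))$. The part $\Delta_k$ of degree $k$ of this determinant is a complex partition function: it is a signed sum of weights $\pi_\sigma$ over the families $\sigma$ of disjoint cycles of total length $k$. Suppose that the phases of the weights are uniform. The two steps of \cite{MRV}, Jensen's inequality over the phases and subadditivity over the moduli, give for $q\le2$
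\[
\E|\Delta_k|^q\le\E\Big(\sum_\sigma|\pi_\sigma|^2\Big)^{q/2}\le\E\sum_\sigma|\pi_\sigma|^q\approx m(q,z)^k .
\]
An interpolation removes the assumption on the phases. The determinant is therefore tight on $O$, and the method of \cite{BCG,Coste} gives (i).

Now let $R(z)>1$, and consider the solution of $u=\1+Wu$. If the typical entries of the resolvent were small, then $u_1$ would be a partition function on a Galton--Watson tree, with independent boundary values drawn from the coordinates of $u$. Such a sum is as large as its conditional standard deviation, which grows like $R(z)^k$ with the depth $k$. In the glassy phase this growth comes from the extremal particles. So $u_1$ would often exceed almost all the other coordinates, which symmetry forbids. Typical resolvent entries are therefore not small on $\{R>1\}$, whereas they tend to $0$ on $\{R<1\}$.

Finally, suppose that a disc meeting both regions contains boundedly many eigenvalues. Attaching a path to the graph hardly changes its law. Three paths of different lengths then make a suitable sum of resolvent entries omit three values, except at finitely many points. By Montel's theorem, its convergence to $0$ spreads over the whole disc, a contradiction. Analytic continuation of the determinant itself was proposed as a route to the lower bound in \cite{Coste}, without proof. The device of planting vertices of high degree at a small cost in total variation appears in \cite{SSS}.

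\subsection{Discussion of other models}

For a fixed weight with $\E[|\xi|^2\ln_+|\xi|]<\infty$ and $D=0$, the glassy phase disappears when $d$ is large. This agrees with the dense case \cite{BCG}, where the variance alone determines the spectral radius. For the block models of \cite{CS}, we expect Theorem \ref{main} to hold with $m(q,z)$ replaced by a Perron eigenvalue, but we do not prove this. Models with prescribed degrees would need a different planting construction. Even for \eqref{model}, we make no claim about the interior of $\Sigma$, and we obtain a linear count of eigenvalues near the edge only in the setting of (iii).

\section{Proof of theorem \ref{main}}

For $z\in\Omega$, we write $W_{ij}(z)=A_{ij}/(z-D_i)$, with $W(\infty)=0$. For a square matrix $X$, we denote by $X_S$ its principal submatrix on $S$, and we set $\Delta_k(X)=\sum_{|S|=k}\det X_S$. The function
\begin{equation}\label{defP}
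P_n(z)=\frac{\det(z-M_n)}{\prod_i(z-D_i)}=\det(I-W(z))=\sum_{k\ge0}(-1)^k\Delta_k(W(z))
\end{equation}
is holomorphic on $\Omega\cup\{\infty\}$, and its zeros are the eigenvalues in $\Omega$. For an $N\times N$ matrix $B$, we measure the typical size of the resolvent by
\[
\Gamma(B,z)=\frac1{N^2}\sum_{i,j}\min\big(1,|(z-B)^{-1}_{ij}|\big),
\]
with $\Gamma(B,z)=1$ if $z$ is an eigenvalue. Since we only assume $np_n\to d$, all statements also apply to $M_n$ with a fixed number of vertices removed.

\subsection{Proof of theorem \ref{main}}

We use the lemmas of the next subsection, whose proofs do not depend on this one.

\medskip\noindent\emph{Step 1: convergence of the determinant.}
Each point of $\widehat O$ is the centre of a disc $V^+\subset\widehat O$ (in the coordinate $1/z$ at infinity) on which $\sup m(q,\cdot)<\theta$, for some $q\in(0,2]$ and $\theta<1$. Let $V$ be the concentric disc of half the radius. If $f$ is a random holomorphic function, then $|f|^q$ is subharmonic, so
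\begin{equation}\label{submean}
\E\sup_V|f|^q\le C\sup_{z\in V^+}\E|f(z)|^q .
\end{equation}
By Lemma \ref{moment}, for $n$ large and all $k$,
\begin{equation}\label{tail}
\E\sup_V|\Delta_k(W)|^q\le C\theta^k .
\end{equation}
Let $P_n^{\le k}$ be the sum in \eqref{defP} stopped at the index $k$. Markov's inequality and a finite covering give, for every compact $\mathcal K\subset\widehat O$ and $\eta>0$,
\begin{equation}\label{trunc}
\lim_{k\to\infty}\limsup_{n\to\infty}\P\Big(\sup_{\mathcal K}|P_n-P_n^{\le k}|>\eta\Big)=0 .
\end{equation}

The term $(-1)^k\Delta_k(W)$ is the sum of $\prod_c(-\pi_c)$ over the families of vertex-disjoint directed cycles of the graph with total length $k$. Here $\pi_c$ is the product of the $W_{ij}$ along $c$. For fixed $k$, it is classical that the cycles of length at most $k$ are disjoint with probability $1-o(1)$, and that their numbers converge to independent Poisson variables of means $d^\ell/\ell$. Disjoint cycles have independent marks. So $P_n^{\le k}$ converges in total variation to $F_0+\dots+F_k$, where the $F_j$ are defined by the formal series
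\begin{equation}\label{formal}
\sum_{j\ge0}F_j(z)w^j=\prod_c\big(1-w^{|c|}\pi_c(z)\big)
\end{equation}
over the Poisson family of cycles. By Fatou's lemma, the $F_k$ satisfy \eqref{tail}. Hence $F=\sum_kF_k$ is almost surely holomorphic on $\widehat O$, and $P_n\to F$ in law for locally uniform convergence.

\medskip\noindent\emph{Step 2: the zeros of $F$.}
Keep $V,q,\theta$, and fix $t>1$ with $t^q\theta<1$. By \eqref{submean},
\[
\E\sum_c t^{q|c|}\sup_V|\pi_c|^q\le C\sum_{\ell\ge1}(t^q\theta)^\ell/\ell<\infty .
\]
If $q\le1$, the product \eqref{formal} therefore converges absolutely and uniformly for $|w|\le t$ and $z\in V$. So $F=\prod_c(1-\pi_c)$ on $V$. In this case $\mu=1$ has no root in $V\cap O'$, because there $|\mu(z)|\le m(1,z)<1$ by convexity in $q$.

If $q\in(1,2]$, then $V\subset O'$. Put $S_\ell=\sum_{|c|=\ell}\pi_c$, which has mean $\mu^\ell/\ell$. The von Bahr--Esseen inequality \cite{vBE}, in its form for Poisson sums, gives
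\[
\E|S_\ell(z)-\mu(z)^\ell/\ell|^q\le C\,\E\sum_{|c|=\ell}|\pi_c(z)|^q\le C\theta^\ell,\qquad z\in V^+ .
\]
Using \eqref{submean} again, and $q\le2$, we see that the series and the product in
\[
(1-w\mu)\,\exp\Big(-\sum_{\ell\ge1}w^\ell\big(S_\ell-\mu^\ell/\ell\big)\Big)\prod_c\big(1-w^{|c|}\pi_c\big)e^{w^{|c|}\pi_c}
\]
converge absolutely and uniformly for $|w|\le t$ and $z\in V$. This function of $w$ has the Taylor series \eqref{formal}, so its value at $w=1$ is $F$.

The functions $1-\pi_c$ and $1-\mu$ are holomorphic on the connected set $\Omega$ and tend to $1$ at infinity, so their zeros are isolated. Thus, almost surely, $F$ has isolated zeros, and they form $\mathcal Z$. Hurwitz's theorem gives (i).

\medskip\noindent\emph{Step 3: reduction of (ii) and (iii).}
Let $z_0\in U\cap\partial\Sigma$. If $z_0\notin\Omega$, then $z_0\in\partial\Omega$, so $z_0$ belongs to the support of $D$. Each vertex $i$ without outgoing edges gives a left eigenvector $e_i$ with eigenvalue $D_i$. So $N_n(U)$ is at least a binomial variable with mean of order $n$, and both claims follow.

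If $z_0\in\Omega$, we shrink $U$ to a disc centred at $z_0$ whose closure lies in $\Omega$. By Lemma \ref{subh}, we have $R(z_0)=1$. Since $U$ meets $O$, the maximum principle excludes that $R\le1$ on $U$. We can therefore choose discs $U_-$ and $U_+$ with
\[
\overline{U_-}\subset U\cap\{R<1\},\qquad U_+\subset U\cap\{R>1\}.
\]

\medskip\noindent\emph{Step 4: attaching paths.}
Fix integers $K,L\ge3$ and $\eps>0$. Let $B$ be the principal submatrix of $M_n$ on $\{L+1,\dots,n\}$, and let $G(z)=(z-B)^{-1}$. For an integer $r$, set
\begin{equation}\label{defy}
y_n(z)=\sum_{a,b=1}^r\omega_a\xi_a\;G_{i_aj_b}(z)\;\omega'_b\xi'_b .
\end{equation}
Here the $i_a,j_b$ are uniform vertices of $B$, the $\omega_a,\omega'_b$ are uniform on $\{0,1\}$, the $\xi_a,\xi'_b$ are copies of $\xi$, and all are independent. Let $Z$ be an independent uniform point of $U_+$. By Lemma \ref{resolvent} and Fatou's lemma, there is $\delta>0$ with $\limsup_n\P(\Gamma(B,Z)\le\delta)\le\eps$. By Lemma \ref{amplify}, we can then fix $r$ such that
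\begin{equation}\label{large}
\limsup_{n\to\infty}\P(|y_n(Z)|\le1)\le2\eps .
\end{equation}

For $1\le\ell\le L$, we build an $n\times n$ matrix $M^{(\ell)}$ by adding to $B$ the vertices $1,\dots,L$, with diagonal entries $D_1,\dots,D_L$, and only the following edges:
\begin{itemize}
\item a path $1\to2\to\dots\to\ell$, weighted by new copies $\zeta_1,\dots,\zeta_{\ell-1}$ of $\xi$;
\item an edge $\ell\to i_a$ of weight $\xi_a$ whenever $\omega_a=1$;
\item an edge $j_b\to1$ of weight $\xi'_b$ whenever $\omega'_b=1$.
\end{itemize}
Weights of repeated edges are added; repetitions have probability $o(1)$. We use the same $D_1,\dots,D_L$ and $\zeta_1,\dots,\zeta_{L-1}$ for all $n$. Conditioning on the $\omega_a,\omega'_b$ and applying Lemma \ref{plant}, we get
\begin{equation}\label{close}
\P(M^{(\ell)}\in E)=\P(M_n\in E)+o(1),
\end{equation}
uniformly over the sets $E$ that are invariant under relabelling of the vertices.

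Let $P$ and $P^{(\ell)}$ be the functions \eqref{defP} attached to $B$ and $M^{(\ell)}$. The Schur complement formula gives
\begin{equation}\label{schur}
P^{(\ell)}=P\,(1-a_\ell\,y_n),\qquad a_\ell(z)=\frac{\zeta_1\cdots\zeta_{\ell-1}}{(z-D_1)\cdots(z-D_\ell)} .
\end{equation}
The function $Py_n$ is holomorphic on $\Omega$. The $a_\ell$ have no zeros or poles there. They are pairwise distinct, since they vanish to different orders at infinity.

We claim that
\begin{equation}\label{small}
\int_{U_-}\min(1,|y_n|)\longrightarrow0\quad\text{in probability.}
\end{equation}
For fixed $k$, the probability that $B$ contains a path of length at most $k$ from some $i_a$ to some $j_b$ is $O(1/n)$. Outside this event, $B$ and $M^{(1)}$ have the same cycles of length at most $k$, so $P$ and $P^{(1)}$ have the same truncation at order $k$. Both satisfy \eqref{trunc}, the second by \eqref{close}. Hence $a_1Py_n=P-P^{(1)}$ tends to $0$ in probability, uniformly on $U_-$. Moreover, for almost every $z\in U_-$, the variable $P(z)$ converges in law to $F(z)$, which is almost surely nonzero. So $y_n(z)\to0$ in probability for almost every $z\in U_-$, and \eqref{small} follows.

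\medskip\noindent\emph{Step 5: proof of (ii).}
Let $J_n$ be the number of $\ell\le L$ such that $P^{(\ell)}$ has at most $K$ zeros in $U$. By \eqref{close},
\begin{equation}\label{count}
L\,\P(N_n(U)\le K)-o(1)\le\E J_n\le2+L\,\P(J_n\ge3).
\end{equation}
Every subsequence has a further subsequence along which \eqref{small} holds almost surely. Fix such an outcome. For each triple of lengths, apply Lemma \ref{montel} along those $n$ for which these three lengths are counted in $J_n$. There are finitely many triples, so
\[
\1_{\{J_n\ge3\}}\int_U\min(1,|y_n|)\longrightarrow0
\]
almost surely along the subsequence. This bounded quantity therefore tends to $0$ in $L^1$ along the whole sequence. In particular $\P(J_n\ge3,\ |y_n(Z)|>1)\to0$. Together with \eqref{large} and \eqref{count}, this gives
\[
\limsup_{n\to\infty}\P(N_n(U)\le K)\le\frac2L+2\eps .
\]
As $K$, $L$ and $\eps$ are arbitrary, (ii) is proved.

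\medskip\noindent\emph{Step 6: proof of (iii).}
Let $P_{n,j}$ be the function \eqref{defP} for the upper left $j\times j$ corner of $M_n$, with $P_{n,0}=1$. For almost every $z\in U$, all the $P_{n,j}(z)$ are almost surely nonzero. Fix such a $z$. Then $P_{n,j}=P_{n,j-1}(1-H_j)$, where
\[
H_j=\frac1{z-D_j}\Big(A_{jj}+\sum_{i,l<j}A_{ji}\,G^{(j-1)}_{il}A_{lj}\Big)
\]
and $G^{(j-1)}$ is the resolvent of the previous corner. Multiplying row $j$ of $A$ by a phase preserves the law of $A$, so $H_j$ is rotation invariant. Jensen's formula gives
\[
h_n(z):=\frac1n\E\ln|P_n(z)|=\frac1n\sum_{j=1}^n\E\ln_+|H_j|\ge0 .
\]
The bound $|P_n|\le\prod_{i,j}(1+|W_{ij}|)$ shows that $\frac1n\E\ln_+|P_n|$, and hence $h_n$, is uniformly bounded on $U$. For $z\in U_-$, Lemma \ref{moment} shows that $\E|P_n(z)|^q$ is bounded for some $q>0$, so $h_n(z)\to0$.

Let $z\in U_+$. By the first assertion of Lemma \ref{tree}, there is $\alpha<1$ such that $\alpha d>1$ and $R(z)>1$ remains true when $d$ is replaced by any $d'\in[\alpha d,d]$. Take $j=j_n$ with $jp_n\to d'$. Lemma \ref{resolvent} applies to the corner of size $j-1$. By Lemma \ref{amplify}, for a suitable $r$, the sum \eqref{defy} built on this corner has modulus larger than $e\|z-D\|_\infty$ with probability at least $1/2$, for large $n$. The numbers of edges from $j$ to the corner and from the corner to $j$ are asymptotically independent Poisson variables. So they take each pair of values in $\{0,\dots,r\}^2$ with probability bounded below. Since $A_{jj}=0$ with probability $1-o(1)$, we get $\liminf\P(|H_j|>e)>0$. By extraction of subsequences, this holds uniformly over $\alpha n\le j\le n$. Therefore $\liminf h_n(z)>0$.

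In the sense of distributions, the Laplacian of $h_n$ is $2\pi\,\E N_n/n$. If $\E N_n(U)/n\to0$ along a subsequence, then a weak-$*$ limit of $h_n$ in $L^\infty(U)$ along it is harmonic. It vanishes on $U_-$, hence on $U$. By Fatou's lemma its integral over $U_+$ is positive, a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The maximum $r_\Sigma$ of $|z|$ on $\Sigma$ is attained on $\partial\Sigma$. So (ii) gives $\P(\rho_n\le x)\to0$ for $x<r_\Sigma$. For $x>r_\Sigma$, the set $\{|z|\ge x\}\cup\{\infty\}$ is compact in $\widehat O$. By (i), for all but countably many such $x$, the probability $\P(\rho_n\le x)$ tends to the probability that $\mathcal Z$ has no point in $\{|z|>x\}$. The same argument applies to half-planes, since $\infty\notin\mathcal Z$.

When $D=0$, we have $R(z)=R_0/|z|$. A cycle contributes the roots of $z^\ell=\xi_1\cdots\xi_\ell$ that lie in $O$, and the only possible root of $\mu=1$ is $d\,\E\xi$. The stated formula is then a Poisson void probability.
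\end{proof}

\subsection{Technical lemmas}

\subsubsection*{Study of the determinant}

The first lemma is the counterpart of the fractional moment estimates of \cite{MRV}. It is essential that the constant does not grow exponentially with $k$.

\begin{lemma}\label{moment}
Let $X_{ij}=h_ib_{ij}\xi_{ij}$, where the $h_i$ are independent copies of a complex variable $h$, independent of $A$. Let $q\in(0,2]$, and assume that $m=np\,\E|h\xi|^q$ is finite. Then, for all $k$,
\[
\E|\Delta_k(X)|^q\le(1+2np)\,m^k .
\]
\end{lemma}

\begin{proof}
We may assume $1\le k\le n$. The sum $\Delta_k(X)$ has at most $n^k$ monomials, each using $k$ distinct rows. For $q\le1$, subadditivity gives $\E|\Delta_k(X)|^q\le m^k$.

Let $q=2$, and let $\mathbf J$ denote an all-ones matrix. Write $X=Y+\nu\mathbf J$ with $\nu=\E X_{11}$, so that $|\nu|^2\le pm/n$. The matrix of second moments of a row of $X$ has diagonal entries $m/n$, and its other entries are equal to a constant in $[0,pm/n]$. It is therefore at most $\frac mn(I+p\mathbf J)$ as a quadratic form, and so is the covariance matrix.

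By multilinearity, $\det X_S-\det Y_S$ is $\nu$ times the sum over $i\in S$ of the determinant of $Y_S$ with row $i$ replaced by ones. With $T=S\setminus\{i\}$, this last determinant equals $\det(Y_{tj}-Y_{ti})_{t,j\in T}$, and it is an affine function of the column $(Y_{ti})_{t\in T}$. Summing over $i\notin T$, we obtain
\[
\Delta_k(X)=\sum_{|S|=k}\det Y_S+\nu\,(n-k+1)\sum_{|T|=k-1}\det Z^{(T)},
\]
where
\[
Z^{(T)}_{tj}=Y_{tj}-\frac1{n-k+1}\sum_{i\notin T}Y_{ti},\qquad t,j\in T .
\]
Each term is multilinear in the independent centred rows indexed by $S$ or $T$, so all the terms are orthogonal.

If an $l\times l$ matrix has i.i.d.\ rows with second moment matrix $\Lambda$, the expected squared modulus of its determinant is $l!\det\Lambda$. Thus $\E|\det Y_S|^2\le k!\,(m/n)^k(1+pk)$. The linear forms defining a row of $Z^{(T)}$ vanish on the vector $\1$ and have Gram matrix $I+\mathbf J/(n-k+1)$. Thus
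\[
\E|\det Z^{(T)}|^2\le(k-1)!\,\Big(\frac mn\Big)^{k-1}\frac n{n-k+1}.
\]
Summing, $\E|\Delta_k(X)|^2\le(1+np)m^k+|\nu|^2n^2m^{k-1}\le(1+2np)m^k$.

Let now $1<q<2$. Put $x^{[s]}=(x/|x|)|x|^s$ and $0^{[s]}=0$. This map is multiplicative, so the matrix $X^{[s]}$ obtained by applying it to each entry has the same form as $X$. The cases already treated give
\[
\|\Delta_k(X^{[s]})\|_{1}\le m^k\ \text{ if }\mathrm{Re}\,s=q,\qquad
\|\Delta_k(X^{[s]})\|_{2}\le(1+2np)^{1/2}m^{k/2}\ \text{ if }\mathrm{Re}\,s=q/2 .
\]
Let $q'$ be the conjugate exponent, and let $g$ be a simple random variable with $\|g\|_{q'}=1$. The function
\[
s\mapsto\E\big[\Delta_k(X^{[s]})\,g^{[q'(1-s/q)]}\big]
\]
is bounded and continuous on $q/2\le\mathrm{Re}\,s\le q$, and holomorphic inside. On the two boundary lines it obeys the two bounds above. Write $1=(1-\vartheta)q+\vartheta q/2$. By the three lines theorem, its modulus at $s=1$ is at most $(1+2np)^{\vartheta/2}m^{k/q}$. We conclude by taking the supremum over $g$.
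\end{proof}

\begin{lemma}\label{subh}
The function $\ln R$ is finite, continuous and subharmonic on $\Omega$.
\end{lemma}

\begin{proof}
The moment assumption gives $R(z)<\infty$. If $a>0$ is such that $d\,\P(|\xi/(z-D)|\ge a)\ge1$, then $R(z)\ge a$. We have $\ln R(z)=\Phi(X_z)$, where
\[
X_z=\ln|\xi|-\ln|z-D|,\qquad\Phi(X)=\inf_{s\ge1/2}s\ln\big(d\,\E e^{X/s}\big).
\]
By H\"older's inequality, the expression under the infimum is jointly convex in $(s,X)$. So $\Phi$ is convex. Also $|\Phi(X)-\Phi(X')|\le\|X-X'\|_\infty$, which gives continuity. If a closed disc centred at $z$ lies in $\Omega$, then $X_z$ is the limit in $L^\infty$ of the averages of $X_{z'}$ over equally spaced points $z'$ of its boundary. Convexity then gives the sub-mean inequality.
\end{proof}

The next lemma is deterministic. We use Montel's theorem in the following form: on a domain, the holomorphic functions that omit $0$ and $1$ form a normal family for the spherical metric.

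\begin{lemma}\label{montel}
Let $U_-\subset U$ be discs, and let $a_1,a_2,a_3$ be distinct rational functions without poles in $U$. Let $P_n\not\equiv0$ and $Q_n$ be holomorphic on $U$. Assume that each of the functions $f_{i,n}=P_n-a_iQ_n$ has at most $K$ zeros in $U$. If $y_n=Q_n/P_n$ tends to $0$ in measure on $U_-$, then it tends to $0$ in measure on $U$.
\end{lemma}

\begin{proof}
From any subsequence, extract a further one along which $y_n\to0$ almost everywhere on $U_-$ and the zeros of the $f_{i,n}$ converge in $\overline U$. Remove from $U$ the limits of these zeros and the zeros of the $a_i-a_j$ for $i\ne j$. Only finitely many points are removed, so the remaining set $U'$ is connected. Put
\[
g_n=\frac{(a_2-a_3)f_{1,n}}{(a_1-a_3)f_{2,n}},\qquad\text{so that}\qquad g_n-1=\frac{(a_2-a_1)f_{3,n}}{(a_1-a_3)f_{2,n}} .
\]
On every relatively compact open subset of $U'$, the function $g_n$ omits $0$, $1$ and $\infty$ for $n$ large. By Montel's theorem and a diagonal extraction, we may assume that $g_n$ converges locally uniformly on $U'$, to a holomorphic function or to $\infty$. Almost everywhere on $U_-$, the limit is $(a_2-a_3)/(a_1-a_3)$. By the identity theorem, this is the limit on all of $U'$. Hence $t_n=f_{1,n}/f_{2,n}\to1$ on $U'$, and $y_n=(1-t_n)/(a_1-t_na_2)\to0$ there.
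\end{proof}

\subsubsection*{Study of the partition function on a tree}

Fix $z\in\Omega$. Consider a Galton--Watson tree with Poisson offspring of mean $d$. Its vertices carry independent copies $D_x$ of $D$, and its edges carry independent copies $\xi_{xx'}$ of $\xi$. Put $\pi_x=1$ at the root, and $\pi_{x'}=\pi_x\,\xi_{xx'}/(z-D_x)$ when $x'$ is a child of $x$. Let $\mathcal F_k$ be generated by the vertices $x$ of generation $|x|\le k$ and their values $\pi_x$.

\begin{lemma}\label{tree}
Assume that $R(z)>1$. Then $\inf_{0\le q\le2}m(q,z)>1$, and there is $c_1>0$ with the following property. For every $\delta>0$, there are $k\ge1$, $\eta\in(0,1)$ and $\mathcal T\in\mathcal F_{k-1}$ with $\P(\mathcal T)\ge c_1$ such that, on $\mathcal T$,
\[
\P\Big(\Big|b+\sum_{|x|=k}\pi_xY_x\Big|\ge\max\big(2,\ \eta\max_{|x|=k}|Y_x|\big)\ \Big|\ \mathcal F_{k-1}\Big)\ge\frac1{48}.
\]
This holds for every $b\in\C$ and every i.i.d.\ family $(Y_x)$, independent of the marked tree, with $\P(|Y_x|\ge1)\ge\delta$.
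\end{lemma}

\begin{proof}
We first select a supercritical subtree, as is classical for branching random walks. Let $X=|\xi/(z-D)|$. The continuous functions $q\mapsto d\,\E[X^q;\ 1/T\le X\le T]$ increase with $T$ to $m(q,z)$, which exceeds $1$ at every $q\in[0,2]$. By compactness, one of them exceeds $1$ on all of $[0,2]$. Call $\phi$ its logarithm, and put $c=\min_{[0,2]}\phi>0$. This proves the first assertion.

Set $s=\max(0,-\phi'(2))$. By convexity, $\phi(q)+qs\ge2s+c$ for all $q\ge0$. Cram\'er's theorem for half-lines \cite[Corollary 2.2.19]{DZ}, applied to the truncated variables, gives
\[
\liminf_{l\to\infty}\frac1l\ln\Big(d^{\,l}\,\P(X_1\cdots X_l\ge e^{-ls})\Big)\ge\inf_{q\ge0}\big(\phi(q)+qs\big)\ge2s+c,
\]
where the $X_i$ are independent copies of $X$. So there are $l$ and $a=e^{-ls}\le1$ such that
\[
N=d^{\,l}\,\P(X_1\cdots X_l\ge a)\quad\text{satisfies}\quad Na^2>1 .
\]
Select the root. Then, recursively, select the descendants $x'$ of a selected vertex $x$ that lie $l$ generations below it and satisfy $|\pi_{x'}|\ge a|\pi_x|$. This defines a Galton--Watson process with mean $N>1$ and finite variance. By the Paley--Zygmund inequality, there is $c_1>0$ such that, for every $j$, with probability at least $2c_1$, generation $jl$ contains at least $N^j/2$ vertices with $|\pi_x|\ge a^j$. Call this event $\mathcal T_0$, and put $k=jl+1$.

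We build generation $k$ in two stages. Each vertex of generation $k-1$ gets a Poisson number of \emph{candidates} with mean $2d$, each with its own $\pi_x$ and $Y_x$. Then each candidate is kept if $\omega_x=1$, where the $\omega_x$ are independent and uniform on $\{0,1\}$. Let
\[
\sigma^2=\sum_{x\text{ candidate}}|\pi_xY_x|^2 .
\]
Choose $\kappa>0$ with $\P(|\xi|\ge\kappa\|z-D\|_\infty)\ge1/2$. Independently, each selected vertex of generation $k-1$ has a candidate with $|\pi_xY_x|\ge\kappa a^j$, with probability at least $1-e^{-d\delta}$. Both $N^j$ and $(Na^2)^j$ tend to infinity. By Chebyshev's inequality, we can therefore fix $j$, depending on the law of $Y$ only through $\delta$, such that $\P(\sigma\ge6\mid\mathcal F_{k-1})\ge3/4$ on $\mathcal T_0$.

Let $\mathcal T$ be the part of $\mathcal T_0$ where generation $k-1$ has at most $T'$ vertices, all with $|\pi_x|\ge1/T'$. For $T'$ large, $\P(\mathcal T)\ge c_1$. For $\eta$ small, on $\mathcal T$, all candidates satisfy $|\pi_x|\ge3\eta$ with conditional probability at least $3/4$. So on $\mathcal T$, with conditional probability at least $1/2$,
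\[
\sigma/3\ge\max\big(2,\ \eta\max_{x\text{ candidate}}|Y_x|\big).
\]

Finally, condition on everything except the $\omega_x$, which play the part of the phases. We have $b+\sum_x\omega_x\pi_xY_x=b'+S/2$, where $b'$ is fixed and $S=\sum_x(2\omega_x-1)\pi_xY_x$. Since $\E|S|^2=\sigma^2$ and $\E|S|^4\le3\sigma^4$, the Paley--Zygmund inequality gives $\P(|S|^2\ge\sigma^2/2)\ge1/12$. The variable $S$ is symmetric, and $\max_\pm|b'\pm S/2|\ge|S|/2$. Hence $|b'+S/2|\ge\sigma/3$ with probability at least $1/24$.
\end{proof}

\subsubsection*{Study of the resolvent}

\begin{lemma}\label{plant}
Fix a graph $H$ on $\{1,\dots,h\}$ that is a disjoint union of directed paths, single vertices being allowed. Fix integers $d_v^\pm\ge0$ for $v\le h$. Let $\mathcal A$ be the event that the edges inside $\{1,\dots,h\}$ are exactly those of $H$, and that each $v\le h$ sends exactly $d_v^+$ edges to $\{h+1,\dots,n\}$ and receives exactly $d_v^-$ edges from it. Then
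\[
\sup_E\big|\P(M_n\in E\mid\mathcal A)-\P(M_n\in E)\big|\longrightarrow0,
\]
where $E$ ranges over the measurable sets invariant under relabelling of the vertices.
\end{lemma}

\begin{proof}
Let $X$ count the ordered $h$-tuples of distinct vertices that satisfy the condition defining $\mathcal A$. By symmetry, $\P(M_n\in E\mid\mathcal A)=\E[X\1_{\{M_n\in E\}}]/\E X$. It is thus enough to prove that $\E X^2\le(1+o(1))(\E X)^2$.

If $H$ has $c$ components, then $\E X$ is of order $n^hp^{h-c}$, that is, of order $n^c$. If two counted tuples share a vertex or are joined by an edge, they span a graph on at most $2h$ vertices with at most $2c-1$ weakly connected components. The expected number of such pairs is $O(n^{2c-1})$. For two disjoint tuples, the absence of edges between them has probability $1-o(1)$, and given this absence the two conditions are independent. These pairs contribute at most $(1+o(1))(\E X)^2$.
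\end{proof}

The following lemma is the main step of the lower bound.

\begin{lemma}\label{resolvent}
If $z\in\Omega$ and $R(z)>1$, then $\lim_{\delta\to0}\limsup_{n\to\infty}\P(\Gamma(M_n,z)\le\delta)=0$.
\end{lemma}

\begin{proof}
Otherwise, there are $c_0>0$ and $\delta_n\to0$ such that $\P(\Gamma(M_n,z)\le\delta_n)\ge c_0$ along a subsequence, to which we restrict. When $z$ is not an eigenvalue, let $u$ be the solution of $u=\1+Wu$. Fix an integer $r>e^d$, and call $2,\dots,r+1$ the \emph{probes}. By symmetry,
\begin{equation}\label{exch}
\P\big(z\text{ is not an eigenvalue and }|u_1|>|u_j|\text{ for all probes }j\big)\le\frac1{r+1}.
\end{equation}
We will bound this probability from below by a constant that does not depend on $r$. Let $k,\eta,\mathcal T$ be given by Lemma \ref{tree} with $\delta=1/(2r)$.

Let $V$ be the set of vertices that can be reached from $1$ by a directed path of length less than $k$, and let $h=|V|$. Reveal the rows of $M_n$ indexed by $V$, in breadth-first order. With probability $1-o(1)$, the edges revealed form a tree that avoids the probes, and this marked tree can be coupled to equal the Galton--Watson tree up to generation $k$. We call \emph{leaves} its vertices of generation $k$; they lie in $V^c$.

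Let $B$ and $C$ be the blocks of $M_n$ indexed by $V^c\times V^c$ and $V^c\times V$. Given the revealed rows, they are independent and have their original laws, which are invariant under permutations of $V^c$. Up to an error $o(1)$ in probability, we may therefore treat the leaves and the probes as independent uniform vertices of $V^c$, independent of $B$ and $C$. Note that $h$ is tight and $\mathcal F_{k-1}$-measurable, and that the law of $(B,C)$ depends on the tree only through $h$.

Let $G=(z-B)^{-1}$, and let $u'$ be the analogue of $u$ for $B$. Let $t$ be the $\lceil(n-h)/(2r)\rceil$-th largest of the numbers $|u'_i|$. We have $u'_i=1$ at each vertex with no outgoing edge in $B$, and the proportion of these vertices tends to $e^{-d}>1/(2r)$. Now apply Lemma \ref{plant} with $h$ isolated vertices. It follows that, for each fixed $h$, the event
\[
\mathcal G=\{\Gamma(B,z)\le2\delta_n,\ t\ge1\}
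\]
has conditional probability at least $c_0-o(1)$.

On $\mathcal G$, the equation $u=\1+Wu$ is equivalent to
\begin{equation}\label{block}
u_{V^c}=u'+GC\,u_V,\qquad u_V=v+\Pi\,GC\,u_V,
\end{equation}
where $\Pi=(I-W_{VV})^{-1}W_{VV^c}$ and $v=(I-W_{VV})^{-1}\1+\Pi u'$. The matrix $W_{VV}$ is nilpotent, the nonzero columns of $\Pi$ are those of the leaves, and
\[
v_1=\sum_{|x|<k}\pi_x+\sum_{|x|=k}\pi_xu'_x .
\]
If $x$ is a leaf or a probe, then, given $B$ and the tree,
\[
\E\sum_{l\in V^c,\ i\in V}\1_{\{C_{li}\ne0\}}\min(1,|G_{xl}|)\le hnp\,\Gamma(B,z).
\]
The number and the moduli of the nonzero entries of $C$ are tight. So on $\mathcal G$, the rows of $GC$ indexed by the leaves and the probes tend to $0$ in probability. The nonzero entries of $\Pi$ and $(I-W_{VV})^{-1}$ are also tight in number and modulus. Hence, on $\mathcal G$ and outside an event of probability $o(1)$, the system \eqref{block} has a unique solution, so that $z$ is not an eigenvalue of $M_n$. Moreover, with $\Lambda=\max(t,\max_{|x|=k}|u'_x|)\ge1$, the vector $v/\Lambda$ is tight, and
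\begin{equation}\label{errors}
\frac{|u_1-v_1|+\max_{j\text{ probe}}|u_j-u'_j|}{\Lambda}\longrightarrow0\quad\text{in probability on }\mathcal G .
\end{equation}

Condition on $\mathcal F_{k-1}$ and $B$, on the event $\mathcal T\cap\mathcal G$. The variables $Y_x=u'_x/t$ at the leaves are i.i.d., and $\P(|Y_x|\ge1)\ge1/(2r)$. By Lemma \ref{tree}, with probability at least $1/48$ we have $|v_1|\ge\max(2t,\eta\Lambda)$. Independently, each probe satisfies $|u'_j|>t$ with probability at most $1/(2r)$. So all probes satisfy $|u'_j|\le t$ with probability at least $1/2$. When both events occur,
\[
|v_1|-\max_{j\text{ probe}}|u'_j|\ge|v_1|/2\ge\eta\Lambda/2 .
\]
By \eqref{errors}, the probability in \eqref{exch} is then at least $c_0c_1/96-o(1)$. As $c_0$ and $c_1$ do not depend on $r$, this contradicts \eqref{exch} for $r$ large.
\end{proof}

\begin{lemma}\label{amplify}
For all $\delta,\eps\in(0,1)$ and $T\ge1$, there is an integer $r$ with the following property. If $G$ is a deterministic $N\times N$ matrix with $N^{-2}\sum_{i,j}\min(1,|G_{ij}|)\ge\delta$, then the sum $y$ defined as in \eqref{defy} satisfies $\P(|y|\le T)\le\eps$.
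\end{lemma}

\begin{proof}
We first show that, for $r$ large,
\begin{equation}\label{LO}
\P\Big(\Big|\sum_{a\le r}\omega_a\xi_aX_a\Big|\le T\Big)\le\eps/4
\end{equation}
for every i.i.d.\ family $(X_a)$, independent of the $\omega_a$ and $\xi_a$, with $\P(|X_a|\ge\delta/4)\ge\delta/4$. There is $\kappa>0$, depending only on $\delta$ and the law of $\xi$, such that the real or the imaginary part of $\xi_aX_a$ has modulus at least $\kappa$ with probability at least $\kappa$. Say it is the real part. With probability $1-O(1/r)$, this happens for at least $\kappa r/2$ indices. Given the $\xi_aX_a$, the Erd\H{o}s--Littlewood--Offord inequality \cite{Erd} then says that the real part of the sum lies in any given open interval of length $\kappa$ with probability $O((\kappa r)^{-1/2})$. Covering $[-T,T]$ by such intervals proves \eqref{LO}.

Call a row of $G$ \emph{rich} if a proportion at least $\delta/4$ of its entries have modulus at least $\delta/4$. In any other row, the average of $\min(1,|G_{ij}|)$ is at most $\delta/2$. So at least $\delta N/2$ rows are rich. Put $s_i=\sum_bG_{ij_b}\omega'_b\xi'_b$. By \eqref{LO}, we have $\P(|s_i|\le T)\le\eps/4$ for each rich row $i$. By Markov's inequality, with probability at least $1-\eps/2$, at least half of the rich rows satisfy $|s_i|>T$. On this event, we apply \eqref{LO} to $y=\sum_a\omega_a\xi_as_{i_a}$, conditionally on $(s_i)$.
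\end{proof}

\end{document}
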